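\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Global solutions of the 2D modified Zakharov-Kuznetsov equation down to the scaling index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\re[1]{(\ref{#1})}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\la{\lessapprox}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\supp{\operatorname{supp}}

\begin{document}
\maketitle

\noindent{\bf Abstract.}\, The equation $\partial_tu+\Delta\partial_xu=\pm\partial_x(u^3)$ on $\R^2$ is $L^2$-critical, but it cannot be solved by iteration in $H^s$ when $s<1/4$. In the defocusing case we prove global a priori bounds, and the existence of global solutions in $C(\R,H^s)$, for data of any size and every $0<s<1$. The $H^s$ norm grows more slowly than any power of time. In the focusing case we obtain a priori bounds and existence for $s>1/6$, globally in time below the mass of the ground state.
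\\

\noindent{\bf Keywords:} Zakharov-Kuznetsov equation, low regularity, interaction Morawetz estimates\\
{\bf AMS Classification:} 35Q53, 35B45, 35A01

\section{Introduction}
We study real solutions of the modified Zakharov-Kuznetsov equation
\begin{equation}\label{mzk}
u_t+\Delta u_x=\nu(u^3)_x,\qquad u(0)=u_0\in H^s(\R^2),
\end{equation}
which is defocusing for $\nu=1$ and focusing for $\nu=-1$. It is the case $k=2$ of the generalized equation with nonlinearity $\pm u^ku_x$, and its scaling index is $s=0$.

Ribaud and Vento \cite{RV} proved local well-posedness in the whole subcritical range for $k\ge4$, and pointed out the gaps remaining for $k=2,3$. The gap for $k=3$ was closed by Gr\"unrock \cite{G}. For $k=2$ the result of \cite{RV} is $s>1/4$. Kinoshita \cite{Ki} added the endpoint and showed that the flow is not $C^3$ below it, so no contraction argument can go further. The question is then whether solutions can be controlled, and constructed, in $H^s$ for $0<s<1/4$.

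A solution is called \emph{smooth} if it is continuous with values in $H^\infty$. By an \emph{$H^s$ solution} we mean a distributional solution $u\in C_tH^s\cap L^4_{loc}$ which is, on compact time intervals, a limit of smooth solutions in $C_tH^s$. In particular it conserves the $L^2$ norm.

\begin{theorem}\label{th1}
Let $\nu=1$ and $0<s<1$. Every $u_0\in H^s(\R^2)$ is the initial value of a global $H^s$ solution of \re{mzk}. This solution, and every smooth solution, satisfies
\begin{equation}\label{growth}
\|u(t)\|_{H^s}\le C(1+|t|)^\delta
\end{equation}
for all $\delta>0$, where $C$ depends only on $s$, $\delta$ and a bound for $\|u_0\|_{H^s}$.
\end{theorem}

Let $Q$ be the ground state of $\Delta Q-Q+Q^3=0$.

\begin{theorem}\label{th2}
Let $\nu=-1$ and $1/6<s<1$. For each $A$ there are $T,C>0$ such that every $u_0$ with $\|u_0\|_{H^s}\le A$ is the initial value of an $H^s$ solution on $[-T,T]$ with $\|u(t)\|_{H^s}\le C$. It is smooth if $u_0\in H^\infty$. If $\|u_0\|_{L^2}<\|Q\|_{L^2}$, there is a global $H^s$ solution, and it satisfies \re{growth} with $\delta=\delta(s)$ and $C=C(s,A,\|u_0\|_{L^2})$.
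\end{theorem}

To our knowledge no $H^s$ bound, even for short times, was known for $0<s<1/4$. Global bounds were known for $s>53/63$ by Linares and Pastor \cite{LP2}, for $s>3/4$ by Bhattacharya, Farah and Roudenko \cite{BFR}, and for $s>2/3$ by Nowicki-Koth \cite{NK}. Correia and Kinoshita \cite{CK} treated small data in a scale invariant space with singular Fourier weights. Together with \cite{Ki}, our global bounds give global well-posedness for $s\ge1/4$. Below $1/4$ we claim neither uniqueness nor continuous dependence. We also leave open $s=0$, and $0<s\le1/6$ in the focusing case.

By the linear change of variables of \cite{GH} and a multiplication of $u$ by a constant, \re{mzk} becomes
\begin{equation}\label{sym}
u_t=i\omega(D)u+i\nu\ell(D)u^3,
\end{equation}
where $\zeta=(\xi,\eta)$, $\ell=\xi+\eta$, $e=\xi^2-\xi\eta+\eta^2$ and $\omega=\ell e=\xi^3+\eta^3$. We work with \re{sym} from now on, and write $M_*$ for the squared $L^2$ norm of the image of $Q$. The dispersion degenerates on the axes $\xi\eta=0$. For $s<1/4$, a wave packet with frequency near an axis need not stay close to a free wave.

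We therefore rely on local conservation laws. Near the $\xi$-axis the equation has a Morawetz estimate in the $x$ direction. The first main point is that this estimate also controls the effect of the degenerate $y$ direction on the flux of mass and energy, through a correction which is local in $x$ but not in $y$. The second is an induction on the length of the time interval, which reaches any polynomial time scale in the presence of a large low frequency part.

Almost conserved energies come from \cite{CKSTT}, and a priori bounds below $H^{1/4}$ for the modified KdV equation were proved in \cite{CHT}. The use of corrected density-flux identities in frequency localized interaction Morawetz estimates is due to Ifrim and Tataru \cite{IT}; see also \cite{PV}. With Martinez \cite{IMT}, they reached the full subcritical range in this way for small solutions of 1D cubic Schr\"odinger equations.

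We use the fact that smooth solutions exist as long as their $H^1$ norm is bounded \cite{BL,LP}, and two further tools. Let $U(t)=e^{it\omega(D)}$. For $F$ defined on a time interval $I$, set
\[
\|F\|_{\cV}^2=\sup\sum_j\Big\|\int_{I_j}U(-t)F(t)\,dt\Big\|_{L^2}^2,
\]
the supremum being over finite families of disjoint subintervals. If $v_t=i\omega(D)v+F$ and $\hat v$ is supported in a fixed compact set avoiding the axes, then
\begin{equation}\label{str}
\|v\|_{L^4(I\times\R^2)}\lesssim\|v\|_{L^\infty_tL^2}+\|F\|_{\cV}.
\end{equation}
This is the estimate $\||D_xD_y|^{1/8}U(t)\varphi\|_{L^4}\lesssim\|\varphi\|_{L^2}$ of \cite{KPV} combined with the embedding $V^2\subset U^4$, see \cite{HHK}. Next, if $\partial_t\rho_i=\partial_xj_i+S_i$ on $I\times\R$, with decay at infinity, then
\begin{equation}\label{dc}
\Big|\iint(\rho_1j_2-\rho_2j_1)\,dxdt\Big|\lesssim\prod_{i=1,2}\big(\|\rho_i\|_{L^\infty_tL^1_x}+\|S_i\|_{L^1}\big).
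\end{equation}
This div-curl inequality (see \cite{TZ}) follows by differentiating $\iint_{x<x'}\rho_1(x)\rho_2(x')$.

\section{Proof of the main results}
\subsection{Reduction to one frequency scale}
In any dimension, $\vartheta$ denotes a smooth radial cutoff with values in $[0,1]$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Let $P_N=\vartheta(D/N)$, and let $\tau_h$ be the translation by $h\in\R^2$. For dyadic $N$ and a smooth solution on $[0,T]$, put
\[
E_N(t)=\int\min(1,|\zeta|^2/N^2)|\hat u(t)|^2d\zeta,\qquad F_N=P_{N/100}\big((P_Nu)^3-(P_{N/2}u)^3\big),
\]
\[
H_N=N\sup_h\|(\tau_hP_{N/100}u)F_N\|_{L^1([0,T]\times\R^2)},\qquad H_N'=N\|F_N\|_{\cV}.
\]
The last two numbers measure the action of frequency $N$ on much lower frequencies. Replacing $u$ by $N^{-1}u(t/N^3,x/N,y/N)$ turns $E_{NN'},H_{NN'},H'_{NN'}$ into $E_{N'},H_{N'},H'_{N'}$.

\begin{proposition}\label{main}
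Let $M,K>0$, with $K<9$ if $\nu=-1$. There are $\e_0,C>0$ with the following property. Let $0<\e\le\e_0$, and let $u$ be a smooth solution on $[0,T]$ with $T\le\e^{-K}$, $\|u\|_{L^2}^2\le M$ and $\sup_tE_1(t)\le\e$. Assume that
\begin{equation}\label{H}
H_N\le\e^{6/5},\qquad H_N'\le\e^{1/2}
\end{equation}
for all $N\ge2$. Then \re{H} holds for $N=1$, and for smooth $W:\R^2\to[0,1]$,
\begin{equation}\label{mass1}
\Big|\int W\big((P_1u(t))^2-(P_1u_0)^2\big)\Big|\le\e^{7/6}+CT\|\nabla W\|_{L^\infty}.
\end{equation}
If $\nu=1$, or $M<M_*$, or $T\le\e$, then also
\begin{equation}\label{en1}
E_1(t)\le CE_1(0)+\e^{7/6}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
By the symmetry $u(-t,-x,-y)$ it suffices to consider $t\ge0$. Choose $\sigma\in(6s/7,s)$ and $K>3/(2\sigma)$. If $\nu=-1$ we also require $K<9$, which is possible because $s>1/6$.

\emph{Step 1: all scales.} Let $u$ be smooth with $\|u\|_{L^2}^2\le M$, let $N_0$ be large, and suppose that
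\begin{equation}\label{boot}
T\le N_0^{2\sigma K-3},\qquad \sup_{[0,T]}E_N\le N^{-2\sigma}\quad\text{for }N\ge N_0.
\end{equation}
By smoothness, $H_N$ and $H_N'$ decay faster than any power of $N$. We can thus apply Proposition \ref{main} at scale $N$ with $\e=N^{-2\sigma}$, by downward induction on $N$. For all $N\ge N_0$ we get
\begin{equation}\label{massN}
\Big|\int W\big((P_Nu(t))^2-(P_Nu_0)^2\big)\Big|\le N^{-7\sigma/3}+CTN^2\|\nabla W\|_{L^\infty}.
\end{equation}
In particular $M_N=\|u\|_{L^2}^2-\|P_Nu\|_{L^2}^2$ satisfies
\begin{equation}\label{tail}
M_N(t)\le M_N(0)+N^{-7\sigma/3}.
\end{equation}
If $\nu=1$, or $M<M_*$, or $T\le N^{-3-2\sigma}$, we also get
\begin{equation}\label{enN}
E_N(t)\le CE_N(0)+N^{-7\sigma/3}.
\end{equation}

\emph{Step 2: a priori bounds.} Let $\|u_0\|_{H^s}\le A$, so that $E_N(0)\le A^2N^{-2s}$. Suppose first that $\nu=1$ or $M<M_*$, and take $N_0\sim C_A(1+T)^{1/(2\sigma K-3)}$ with $C_A$ large. Then \re{enN} improves the bound on $E_N$ in \re{boot} by a factor $2$. Since $\sup_{N\ge N_0}N^{2\sigma}E_N(t)$ is continuous in $t$, \re{boot} holds. As $7\sigma/3>2s$, \re{tail} gives
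\[
\|u(t)\|_{H^s}^2\lesssim MN_0^{2s}+\sum_{N\ge N_0}N^{2s}M_N(t)\lesssim MN_0^{2s}+A^2+1.
\]
This is \re{growth}, since $K$ is arbitrarily large when $\nu=1$. In these cases smooth solutions are global by conservation of energy.

For $\nu=-1$ and arbitrary mass, fix $N_0$ large, then $N_1\gg N_0$, and let $T=N_1^{-3-2\sigma}$. For $N\le N_1$ we use \re{enN}. For $N>N_1$ we use \re{tail} and
\begin{equation}\label{EM}
E_N\lesssim M(N_0/N)^2+\sum_{N_0\le N'\le N}(N'/N)^2M_{N'},
\end{equation}
which give $E_N\lesssim_{A,N_0}N^{-2s}$. The bootstrap closes again. Moreover a smooth solution cannot break down on $[0,T]$. Indeed, for smooth data, \re{tail} and \re{EM} give \re{boot} with any $\sigma'<\min(1,7\sigma/6)$ and a larger $N_0$. After finitely many repetitions $7\sigma/3>2$, and \re{tail} bounds the $H^1$ norm.

\emph{Step 3: existence.} Let $u_n$ be the smooth solution with data $P_nu_0$. By \re{tail}, the high frequency tails of $u_n(t)$ in $H^s$ are small, uniformly in $n$ and $t\le T$. By \re{massN}, with $N$ large and then $W=1-\vartheta(\cdot/R)$ with $R$ large, so are the spatial tails in $L^2$. Hence the $u_n(t)$ lie in a compact subset of $H^s$.

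Kato's identity for $W=\tanh(x+y)$ reads
\[
\frac d{dt}\int Wu^2=-3\int W'(|\nabla u|^2+\nu u^4)+2\int W'''u^2.
\]
Writing $u^4=u^3P_Nu+u^3(u-P_Nu)$ and using $\|W'u^3\|_{L^2}\lesssim\|\nabla(W'u^3)\|_{L^1}$, we find
\[
\int W'u^4\lesssim\|P_Nu\|_{L^4}^4+\|u-P_Nu\|_{L^2}^2\int W'(|\nabla u|^2+u^2).
\]
Taking $N$ large shows that $u_n$ is bounded in $L^4_{loc}([0,T]\times\R^2)$, for either sign. The equation then gives equicontinuity in time with values in $H^{-10}_{loc}$. So a subsequence converges in $C([0,T],H^s)$, and by interpolation in $L^3_{loc}$. The limit is an $H^s$ solution. A diagonal argument gives the global statements.
\end{proof}

\subsection{Induction on the length of the time interval}
From now on $u$ is as in Proposition \ref{main}. We write $X\la Y$ for $X\le C|\log\e|^CY$. Constants may depend on $M$, $K$ and the fixed symbols involved, but not on $u$, $\e$ or the time interval.

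A \emph{piece} is a function $v=m(D)u$ with $m\in C_c^\infty(\R^2)$, and $\supp m$ is its \emph{spectrum}. It is \emph{small} if $0\notin\supp m$. A \emph{free wave} is a function $m(D)U(t)\varphi$ with $\|\varphi\|_{L^2}^2\le\e$. Put $[v](t,x)=\int|v|^2dy$. By Bernstein's inequality,
\[
\|v\|_{L^2}^2+\|[v]\|_{L^\infty}+\|v\|_{L^\infty}^2\lesssim\e
\]
at each time for small pieces, free waves and gradients of pieces. For a general piece, $\|v\|_{L^2}^2+\|[v]\|_{L^\infty}\lesssim1$ and $\|v\|_{L^\infty}^2\la\e$. The last bound follows by splitting $\int|\hat v|$ at $|\zeta|=\e^{1/2}$.

Space-time norms are taken over an interval $I\subset[0,T]$. Define
\[
\cB(v,w)=\sup_h\iint[\tau_hv][w]\,dxdt,\qquad Z(v,w)=\partial_x\big(v(t,x,y)\bar w(t,x,y')\big).
\]
For $a>0$ let $\cR_a=\{|\xi-a|<ca,\ |\eta|<ca\}$, where $c$ is a small absolute constant. We consider the following estimates, together with those obtained by exchanging $x$ and $y$.
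\begin{itemize}
\item[(E1)] If $v$ is a small piece or a free wave, $w$ is a piece, and $|\xi|\ne|\xi'|$ on the product of their spectra, then $\cB(v,w)\la\e L$ and $\cB(v,\nabla w)\la\e^{3/2}L$. If $w$ is small, then $\cB(v,w)\la\e^2L$.
\item[(E2)] If the spectrum of a piece $v$ avoids the axes, then $\|v\|_{L^4}^4\la\e^2L$.
\item[(E3)] For pieces $v,w$ with spectra in the same $\cR_a$, $\sup_h\|Z(\tau_hv,w)\|_{L^2}^2\la\e^2L$.
\item[(E4)] For the same $v,w$, $\cB(v,w^2)\la\e^2L$.
\end{itemize}

We claim that they hold on $[0,T]$ with $L=1$. For $|I|\le1$ this follows from Bernstein's inequality. Fix $0<\kappa\le1/100$, with $8\kappa\le9-K$ if $\nu=-1$. If the estimates hold with $L=1$ on all intervals of length at most $\e^{-j\kappa}$, then by subdivision they hold with $L=\e^{-\kappa}$ on those of length at most $\e^{-(j+1)\kappa}$. The claim thus follows from $\lceil K/\kappa\rceil$ applications of the next statement.

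\begin{proposition}\label{ind}
If {\rm(E1)--(E4)} hold on $I$ for all symbols with $L=\e^{-\kappa}$, then they hold on $I$ for all symbols with $L=1$.
\end{proposition}

Each improved estimate will use the hypothesis for only finitely many symbols, independent of $\e$. Until Section \ref{end} we assume this hypothesis, and $L=\e^{-\kappa}$.

Call a pair $(\zeta,\zeta')$ \emph{bad} if $\zeta$ lies on an axis and $\zeta'=\pm\zeta$, and \emph{good} otherwise. Thus a pair is good if $|\xi|\ne|\xi'|$, or $|\eta|\ne|\eta'|$, or both points are off the axes. These are open conditions.

\begin{lemma}\label{cons}
The following bounds hold uniformly under translations of each factor.
\begin{itemize}
\item[(a)] $\|vw\|_{L^2}^2\la\e^{5/4}L$ if $v$ is a piece or a free wave, $w$ is a piece, and their spectra form only good pairs.
\item[(b)] $\|vww'\|_{L^2}^2\la\e^2L$ for pieces $v,w,w'$ with $v$ small.
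\item[(c)] $\cB(v,w^2)\la\e^2L$ for any piece $w$, if $v$ is a piece with spectrum in some $\cR_a$.
\end{itemize}
\end{lemma}

\begin{proof}
We may split the spectra into small balls. Since $u$ is real, we may also replace a spectrum by its opposite.

(a) If both spectra avoid the axes, use (E2) and \re{str}. Otherwise, say $|\xi|\ne|\xi'|$. After exchanging $v$ and $w$ if necessary, (E1) applies. We conclude by $[vw]\le2[v][w]^{1/2}[w_y]^{1/2}$ and Cauchy-Schwarz.

(b) If $w$ or $w'$ has spectrum close to $0$, use (a) and the $L^\infty$ bound. Otherwise it suffices to know that $\|v\|_{L^6}^6\la\e^2L$ for small pieces. This follows from (E2) off the axes, and from (E4) and $[v^3]\lesssim[v][v^2]$ in $\cR_a$.

(c) Use (E1) and $\|w\|_{L^\infty}^2\la\e$ if $|\xi|\ne|\xi'|$. Use (E2) and $[v]\lesssim\e$ if the spectrum of $w$ avoids the axes. The remaining case is (E4).
\end{proof}

For a symbol $b(\zeta_1,\dots,\zeta_n)$, let $\Lambda(b)$ be the $n$-linear expression in $u$ with that symbol, normalized by $\Lambda(1)=u^n$. It only depends on the symmetrization of $b$. We abbreviate $\Sigma\zeta=\sum\zeta_j$ and $\Omega=\sum\omega(\zeta_j)$. A \emph{superposition} is an integral over translations against a time independent measure of total mass $\la1$, or a finite sum of such integrals. If $b\in C_c^\infty$ and $\prod m_j(\zeta_j)=1$ on $\supp b$, Fourier inversion shows that $\Lambda(b)$ is a superposition of the products $\prod\tau_{h_j}m_j(D)u$. We use this without comment, after partitions of unity.

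A piece $v=m(D)u$ solves $v_t=i\omega(D)v+\cN(v)$. For a large dyadic constant $R$ we have $\cN=\cN^\flat+\cN^\sharp$, with
\[
\cN^\flat(v)=i\nu(\ell m)(D)(P_Ru)^3,\qquad\cN^\sharp(v)=i\nu\sum_{N>R}(\ell m)(D)F_N.
\]
If $R$ is large in terms of the spectra of the pieces $v$ and $w$, then \re{H} gives
\begin{equation}\label{sharp}
\sup_h\|\tau_hw\,\cN^\sharp(v)\|_{L^1}\lesssim\e^{6/5},\qquad\|\cN^\sharp(v)\|_{\cV}\lesssim\e^{1/2}.
\end{equation}
We choose $R$ anew at each use. If $v$ is small, Lemma \ref{cons}(b) gives $\|\cN^\flat(v)\|_{L^2}^2\la\e^2L$. If $v$ has spectrum in $\cR_a$, then H\"older's inequality, Lemma \ref{cons}(c) and \re{sharp} give
\begin{equation}\label{six}
\sup_{h,h'}\iint[\tau_hv]\int|\tau_{h'}v\,\cN(v)|\,dy\,dxdt\la\e^2L.
\end{equation}

Finally we record an elementary \emph{trace bound}. Multiply several kernels $Z_i(y,y')$, identifying their arguments so that each variable occurs exactly twice. The $L^1$ norm of the product is at most the product of the trace norms. Indeed, for kernels of rank one this is Cauchy-Schwarz, and the general case follows from the singular value decomposition. For kernels of bounded frequency a variable may also occur four times, at the cost of a constant. At fixed $(t,x)$ the kernel $Z(v,w)$ has rank at most two, so its trace norm is at most $\sqrt2$ times its $L^2_{yy'}$ norm.

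\subsection{Balance laws}
Let $O=-O$ be an open set. We call $J$ an \emph{$O$-correction} if its norms in $L^\infty_tL^1_{xy}$, $L^\infty_{tx}L^1_y$ and $L^\infty_{ty}L^1_x$ are $\la\e$, and
\begin{equation}\label{corr}
|J|\le\e^{2/3}G+G',\qquad\|G'\|_{L^1}\la\e^{4/3}L,
\end{equation}
where $G$ is a superposition of functions $|\tau_hw|^2$, for pieces $w$ with spectrum in $O$. A product of four or six pieces, two of which have spectrum in $O$, is an $O$-correction. So is a product of four pieces if one has spectrum in $O$ and another is small, by Young's inequality and Lemma \ref{cons}(b).

\begin{lemma}\label{bal}
Let $v=m(D)u$, where $m\in C_c^\infty(O)$ may be vector valued. Assume that $|m|^2=c_1+c_2e$ near $0$, for constants $c_1,c_2$. Then
\begin{equation}\label{law}
\partial_t(|v|^2+J_0)=\partial_x(j^x+J_1)+\partial_y(j^y+J_2)+S,
\end{equation}
where $j^x=|v_x|^2-2\operatorname{Re}\bar vv_{xx}$, $j^y$ is defined likewise, the $J_i$ are $O$-corrections, and $\|S\|_{L^1}\la\e^{6/5}$. Moreover, for a small constant $\lambda>0$,
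\begin{equation}\label{J0}
\|J_0-\tfrac{\nu c_2}2(P_\lambda u)^4\|_{L^\infty_tL^1}\la\e^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $F\equiv0$ if $F=\partial_tJ_0+\partial_xJ_1+\partial_yJ_2+S$ with $O$-corrections $J_i$ and $\|S\|_{L^1}\la\e^{6/5}$. By \re{sharp} we have to show that $2\operatorname{Re}\bar v\cN^\flat(v)\equiv0$. This expression is $\Lambda(q)$ with $q\in C_c^\infty(\R^8)$ symmetric. At each point of $\supp q$, some $\zeta_j$ belongs to $\pm\supp m$ and the sum of the other three belongs to $\mp\supp m$. On $\Sigma\zeta=0$,
\begin{equation}\label{q}
q=-\frac{i\nu}4\prod_j\vartheta(\zeta_j/R)\sum_j\phi(\zeta_j),\qquad\phi(\zeta)=\ell(\zeta)\big(|m(\zeta)|^2+|m(-\zeta)|^2\big),
\end{equation}
and $\phi$ is odd.

We show that $\Lambda(\Theta q)\equiv0$ for a cutoff $\Theta$ to a small neighborhood of a point of $\supp q$. If four frequencies cannot be split into two good pairs, three of them are equal up to sign and lie on an axis. So, up to permutations, the following cases are exhaustive.

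\emph{Case 1: $\Sigma\zeta\ne0$.} Dividing $\Theta q$ by $i\Sigma\xi$ or $i\Sigma\eta$, we write $\Lambda(\Theta q)$ as a spatial derivative of some $\Lambda(b)$. One frequency is in $O$. Either one of the other three is nonzero, or $0\in\supp m\subset O$. Hence $\Lambda(b)$ is an $O$-correction.

\emph{Case 2: two disjoint good pairs.} By Lemma \ref{cons}(a), $\|\Lambda(\Theta q)\|_{L^1}\la\e^{5/4}L\le\e^{6/5}$.

\emph{Case 3: the point $(\zeta,\zeta,\zeta,-3\zeta)$, with $\zeta\ne0$ on an axis.} Here $\Omega\ne0$, so $\Theta q=i\Omega b$. Then $\partial_t\Lambda(b)-\Lambda(\Theta q)$ is a superposition of terms $w_1w_2w_3\cN(w_4)$ with small pieces $w_j$. Its $L^1$ norm is $\la\e^2L$ by Lemma \ref{cons}(b) and \re{sharp}.

\emph{Case 4: the origin.} Take $\Theta=\prod\vartheta(\zeta_j/\lambda)$ and $f=P_\lambda u$. By \re{q}, $q+\frac{i\nu c_2}2\Omega$ is locally a smooth combination of $\Sigma\xi$ and $\Sigma\eta$. It remains to treat
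\[
\Lambda(i\Omega\Theta)=\partial_tf^4-2\nu(\partial_x+\partial_y)f^6-4\nu f^3(\partial_x+\partial_y)F-4f^3\cN^\sharp(f),
\]
where $F=P_\lambda(P_Ru)^3-f^3$. Only the third term needs comment. Its six-linear symbol vanishes near the origin. Near a point with exactly one nonzero frequency, it is a spatial derivative of an $O$-correction. Near a point with at least two, it is bounded in $L^1$ by two uses of Lemma \ref{cons}(b).

\emph{Case 5: the point $(\zeta,-\zeta,\zeta,-\zeta)$, with $\zeta\ne0$ on an axis.} By symmetry let $\zeta=(a,0)$, $a>0$. Put
\[
(\alpha,\beta)=\zeta_1+\zeta_2,\qquad(\alpha',\beta')=\zeta_1+\zeta_4.
\]
On $\Sigma\zeta=0$, the sum $\sum\phi(\zeta_j)$ is a second difference of $\phi$ with these two increments. So $\Theta q$ is a smooth combination of $\Sigma\xi$, $\Sigma\eta$, $\alpha\alpha'$, $\beta\beta'$, $\alpha\beta'$ and $\alpha'\beta$.

Let $w$ be a piece with spectrum in $O\cap\cR_a$ and symbol equal to $1$ near $\zeta$. Let $\cA$ be the class of symbols $b$, possibly depending on $\e$, which are supported near our point and satisfy $\|\check b\|_{L^1}\la1$. For $b\in\cA$, $\Lambda(b)$ is a superposition of products $w_1\bar w_2w_3\bar w_4$ of translates of $w$. For $\|\gamma\|_{L^\infty(\R)}\lesssim1$ we also define
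\[
\Lambda^\gamma_{ij}(b)=\int_\R\gamma(y')\Lambda\big(e^{-iy'(\eta_i+\eta_j)}b\big)dy'.
\]
In other words, the product of the factors $i$ and $j$ is convolved in $y$ with $\gamma$. Since $|w|^2+[w]\lesssim\e$, both $\Lambda(b)$ and $\Lambda^\gamma_{ij}(b)$ are $O$-corrections, of size $\la\e^2$ in $L^\infty_tL^1$. We may therefore discard multiples of $\Sigma\xi$ and $\Sigma\eta$. We may also discard multiples of $r_0=\e^K$, since $r_0|I|\le1$.

\emph{The factor $\alpha\alpha'$.} We claim that for $b\in\cA$,
\begin{equation}\label{aa}
\Lambda(pb)\equiv0,\qquad\Lambda^\gamma_{ij}(pb)\equiv0\qquad\text{for }p\in\{\alpha^2,\alpha'^2,\alpha\alpha'\}.
\end{equation}
Indeed $\alpha^2=\alpha\Sigma\xi-(\xi_1+\xi_2)(\xi_3+\xi_4)$. The last term produces $Z(w_1,w_2)Z(w_3,w_4)$, which is $\la\e^2L$ in $L^1$ by the trace bound and (E3). The same applies to $\alpha'^2$. Finally, write $\alpha\alpha'=\mu\cdot(\alpha^2+\alpha'^2+r_0^2)$. A dyadic decomposition of $\mu$ in $(\alpha,\alpha')$, with $O(|\log\e|)$ terms, shows that $\mu b\in\cA$. This proves \re{aa}.

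\emph{The factor $\beta\beta'$.} Take $\gamma=1_{(0,\infty)}$, so that $\Lambda^\gamma_{13}(i(\eta_1+\eta_3)b)=\Lambda(b)$. Modulo polynomial multiples of $\Sigma\xi$ and $\Sigma\eta$,
\[
\Omega=3\alpha\alpha'(\xi_1+\xi_3)+3\beta\beta'(\eta_1+\eta_3).
\]
In $\partial_t\Lambda^\gamma_{13}(b)$, the terms containing $\cN(w)$ are bounded in $L^1$ by \re{six}. Using \re{aa}, we obtain for all $b\in\cA$
\begin{equation}\label{bb}
0\equiv\partial_t\Lambda^\gamma_{13}(b)\equiv\Lambda^\gamma_{13}(i\Omega b)\equiv3\Lambda(\beta\beta'b).
\end{equation}

\emph{The factors $\alpha\beta'$ and $\alpha'\beta$.} By symmetry consider the first. The region $|\alpha|\lesssim r_0$ can be discarded. Split the rest of $b$ into $O(|\log\e|)$ parts $b_r\in\cA$ with $|\alpha|\sim r$. The function $g(\beta)=(1-\vartheta(\beta))/\beta$ belongs to $H^1(\R)$, so its Fourier transform is integrable. We have
\[
\alpha\beta'b_r=\alpha^2\,\frac{r\beta'b_r}\alpha\cdot\frac{\vartheta(\beta/r)}r+\beta\beta'\,\frac{\alpha b_r}r\,g(\beta/r).
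\]
The multiplier $r^{-1}\vartheta(\beta/r)$ is a convolution with a kernel $\gamma$ bounded uniformly in $r$. So the first term is covered by \re{aa} for $\Lambda^\gamma_{12}$, and the second by \re{bb}.

This proves \re{law}. Only Cases 3, 4 and 5 contribute to $J_0$, and in Cases 3 and 5 all four factors are small. This gives \re{J0}.
\end{proof}

\subsection{The case of distinct velocities}
We prove (E1) without loss. Fix points $\zeta,\zeta'$ with $|\xi|\ne|\xi'|$, where $\zeta\ne0$ unless $v$ is a free wave. It suffices to treat the symbols $\vartheta((\cdot-\zeta)/r)$ and $\vartheta((\cdot-\zeta')/r)$ for one small $r=r(\zeta,\zeta')$. The general case follows by a partition of unity and convolution.

There are three situations. If $\zeta'\ne0$, then $w$ is small and we set $\theta=\e$. If $\zeta'=0$, we take either $w=P_ru$ and $\theta=1$, or $w=(\partial_x-\frac12\partial_y,\frac{\sqrt3}2\partial_y)P_ru$ and $\theta=\e$. In the last situation $|w|\sim|\nabla P_ru|$. The required bounds for $\cB(v,w)$ are $\e^2$, $\e$ and $\e^{3/2}$ respectively.

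Apply Lemma \ref{bal} to $v$ and $w$, with small neighborhoods of $\{\pm\zeta\}$ and $\{\pm\zeta'\}$ as the sets $O$. For a free wave, \re{law} holds with $J_i=S=0$. Integrate in $y$, and apply \re{dc} to the laws for $\tau_hv$ and $w$. Its right side is $\la\e\theta$.

The function $v_x-i\xi v$ is the convolution of $v$ with a kernel of mass $O(r)$. Hence $\int j^x\,dy-3\xi^2[v]$ is bounded by $O(r)$ times an average of translates of $[v]$, and similarly for $w$. We estimate the terms containing corrections by \re{corr}, using the hypothesis (E1) for $G$ and the $L^\infty_{tx}L^1_y$ bounds against $G'$. Taking the supremum in $h$,
\[
(3|\xi^2-\xi'^2|-Cr)\,\cB(v,w)\la\e\theta+\e^{4/3}L\theta+
\begin{cases}\e^{8/3}L&\text{if }\zeta'\ne0,\\ \e^{5/3}L&\text{if }\zeta'=0.\end{cases}
\]
Here $C$ is independent of $r$. For $r$ small, the three bounds follow.

\subsection{The case of frequencies off the axes}
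If $\supp m$ and the spectrum of a piece $w$ form only good pairs, then by duality and Lemma \ref{cons}(a) for free waves,
\begin{equation}\label{dual}
\|m(D)(\tau_hw\,G)\|_{\cV}\la\e^{1/8}L^{1/2}\|G\|_{L^2}.
\end{equation}
Let $v=m(D)u$ have spectrum off the axes. Three frequencies whose sum lies in $\supp m$ contain a good pair, and a point of $\supp m$ forms a good pair with any frequency. So \re{dual} and Lemma \ref{cons}(a) give $\|\cN^\flat(v)\|_{\cV}\la\e^{3/4}L$. With \re{str} and \re{sharp}, this proves (E2) without loss.

\subsection{The case of frequencies near an axis}\label{mor}
We turn to (E3) and (E4). Choose real cutoffs $\chi,\psi$ such that $\chi(\xi)\psi(\eta)$ is supported in $\cR_a$ and equals $1$ on the given spectra, with $\psi=1$ near $0$. Put
\[
n=\chi(\xi)^2\psi(\eta)\ell^{-1/2},\qquad v=n(D)u,\qquad w=\chi(D_x)\psi(D_y)u.
\]
The given pieces are convolutions of $v$, and also of $w$, with integrable kernels. So it suffices to bound $Z_h=Z(\tau_hv,v)$ and $\cB(v,w^2)$. The factor $\ell^{-1/2}$ is chosen to make the resonant part of the source independent of $\eta$.

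\emph{Step 1: two balance laws.} Let $\rho_0=[v]$ and $\rho_1=\operatorname{Im}\int\bar vv_x\,dy$. The symbol of $\rho_p$ is $n(\zeta_1)n(-\zeta_2)(\frac{\xi_1-\xi_2}2)^p$. Let $j_p$ be obtained by multiplying it by $\xi_1^2-\xi_1\xi_2+\xi_2^2$. Up to an error $\la\e^{6/5}$ in $L^1$,
\[
\partial_t\rho_p=\partial_xj_p+\int\Lambda(q_p)\,dy,
\]
with $q_p\in C_c^\infty$ symmetric. On $\supp q_p$ at least two frequencies are nonzero, one lies in $\pm\supp n$, and $|\Sigma\xi|<2ca$. The points of $\supp q_p$ with no good pair therefore lie in
\[
\Gamma=\{(\zeta,-\zeta,\zeta,-\zeta):\zeta=(\xi,0),\ \xi\in\supp\chi\}
\]
or in one of its five images under permutations. Let $\Theta=1$ near $\Gamma$, with support close to $\Gamma$. Then $\Lambda(q_p)-6\Lambda(\Theta q_p)$ is handled by Cases 1--3 of Lemma \ref{bal}, and the symbols of the resulting corrections have a good pair at each point of their support.

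Put $\iota_j=(-1)^{j+1}$ and $\zeta_j'=\iota_j(\zeta_j-\Sigma\zeta)$. Near $\Gamma$,
\[
q_p=-\frac{i\nu}4\sum_{j=1}^4\iota_j\,n(\iota_j\zeta_j)n(\zeta_j')\ell(\zeta_j')\big(\iota_j(\xi_j-\tfrac12\Sigma\xi)\big)^p.
\]
Since we integrate in $y$, only $\Sigma\eta=0$ matters. If also $\Sigma\xi=0$, the sum equals $\sum\iota_j\chi(\iota_j\xi_j)^4(\iota_j\xi_j)^p$, which vanishes when $\alpha=0$ or $\alpha'=0$. Hence on $\Sigma\eta=0$
\[
q_p=i(\Sigma\xi)b_p+\alpha\alpha'b_p'
\]
with smooth $b_p,b_p'$, which we extend to be independent of $\eta_3$. At a point where all $\iota_j\xi_j$ equal $\xi_*$, the first order part of $q_1-\xi_*q_0$ is
\[
-\frac{i\nu}4\chi(\xi_*)^4\sum_j(\xi_j-\tfrac12\Sigma\xi)=\frac{i\nu}4\chi(\xi_*)^4\,\Sigma\xi.
\]
Consequently, modulo smooth multiples of $\alpha$, $\alpha'$ and $\xi_3+\xi_4$,
\begin{equation}\label{press}
b_1-\xi_1b_0=\frac\nu4\prod_j\chi(\iota_j\xi_j).
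\end{equation}
We treat $\alpha\alpha'b'_p$ as in the proof of \re{aa}. With $\pi_p=6\int\Lambda(\Theta b_p)dy$, we obtain
\begin{equation}\label{laws}
\partial_t(\rho_p+J_p)=\partial_x(j_p+\pi_p+J_p')+S_p,\qquad\|S_p\|_{L^1}\la\e^{6/5}.
\end{equation}

\emph{Step 2: error terms.} The terms $J_p,J_p'$ are superpositions of expressions $J=\int G\,w'w''dy$, where $w',w''$ are pieces, and $G$ is either the product of a good pair or the diagonal $y=y'$ of a kernel $Z$ as in (E3). Call such terms \emph{harmless}. By Lemma \ref{cons}(a),(c) and (E3),
\begin{equation}\label{harm}
\iint[\tau_hv]|J|\,dxdt\le\|G\|_{L^2}\big\|[\tau_hv]w'w''\big\|_{L^2}\la\e^{5/8}\e^{3/2}L\le\e^2.
\end{equation}
This bounds their products with $\rho_p$ and $j_p$, which are dominated by superpositions of translates of $[v]$. Each of the quartic terms $J_p,J_p',\pi_p$ has two small factors, so its squared $L^2_{tx}$ norm is $\la\e^3L$ by Lemma \ref{cons}(b). Products of two such terms are thus also $\la\e^2$ in $L^1$.

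Let a superscript $h$ denote translation. We apply \re{dc} to the laws \re{laws} for $(\rho_0^h,\rho_1)$ and for $(\rho_0,\rho_1^h)$, and add. This gives $|X_h+Y_h+Y_{-h}|\la\e^2$, where
\[
X_h=\iint(\rho_0^hj_1-\rho_1j_0^h+\rho_0j_1^h-\rho_1^hj_0),\qquad Y_h=\iint(\rho_0^h\pi_1-\rho_1^h\pi_0).
\]

\emph{Step 3: the sextic term.} Let $\zeta_5,\zeta_6$ be the frequencies in $\rho_p^h$. The symbol of $Y_h$ contains the factor
\[
b_1-\tfrac12(\xi_5-\xi_6)b_0=(b_1-\xi_1b_0)+(\xi_1+\xi_6)b_0-\tfrac12(\xi_5+\xi_6)b_0.
\]
The last two terms each produce a kernel $Z$. At fixed $(t,x)$ they are bounded by superpositions of $\e^{1/2}\|Z\|_{L^2_{yy'}}\|w_1w_2w_3\|_{L^2_y}$ with small pieces $w_j$. They thus contribute $\la\e^{5/2}L$. By \re{press}, $6\int\Lambda(\Theta(b_1-\xi_1b_0))dy$ equals $\frac{3\nu}2[w^2]$ up to harmless terms. Here we used that $\prod\chi(\iota_j\xi_j)\,(\Theta-\prod\psi(\iota_j\eta_j))$ vanishes near $\Gamma$, so that each point of its support has a good pair. By \re{harm},
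\begin{equation}\label{Y}
\Big|Y_h-\frac{3\nu}2\iint[\tau_hv][w^2]\Big|\la\e^2.
\end{equation}

\emph{Step 4: the quartic term.} In $X_h$, let $\xi_1,\xi_2$ be the frequencies of $\tau_hv,\tau_h\bar v$, and $\xi_3,\xi_4$ those of $v,\bar v$, so that $\Sigma\xi=0$. With $z=\frac{\xi_1-\xi_2}2$ and $z'=\frac{\xi_3-\xi_4}2$, the multiplier acting on these four factors is
\[
3(z^2-z'^2)(z-z')=-\tfrac32(\xi_1-\xi_4+\xi_3-\xi_2)(\xi_1+\xi_4)(\xi_2+\xi_3).
\]
Thus $X_h=3\operatorname{Re}\langle\tilde Z_h,Z_h\rangle_{L^2}$, where $\tilde Z_h=Z(\tau_hD_xv,v)+Z(\tau_hv,D_xv)$. Now $D_xv-av$ is the convolution of $v$ with a kernel of mass at most $Cca$, with $C$ absolute. Put $\mathcal Z=\sup_h\|Z_h\|_{L^2}^2$. If $c$ is small enough,
\begin{equation}\label{X}
X_h\ge6a\|Z_h\|_{L^2}^2-a\mathcal Z.
\end{equation}

Combining Step 2 with \re{Y} and \re{X}, we get the upper bound
\begin{equation}\label{mora}
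6a\|Z_h\|_{L^2}^2-a\mathcal Z+\frac{3\nu}2\iint([\tau_hv]+[\tau_{-h}v])[w^2]\la\e^2.
\end{equation}
If $\nu=1$, we drop the last term and take the supremum in $h$ to get $\mathcal Z\la\e^2$. Then \re{mora} gives $\cB(v,w^2)\la\e^2$. This proves Proposition \ref{ind} in the defocusing case.

\subsection{The case $\nu=-1$}
The sign of $\nu$ has been used only in the last step. For $\nu=-1$, \re{mora} still gives (E3) without loss once (E4) is known without loss. It therefore suffices to show, for pieces with spectra in $\cR_a$, that
\begin{equation}\label{foc}
\cB(v,w^2)\la\e^2+\e^{11}L^8|I|.
\end{equation}
The last term is at most $\e^2$ because $8\kappa\le9-K$.

We use the notation of Case 5 with six frequencies, where $\iota_j\zeta_j$ lies in a fixed compact subset of $\cR_a$. Let $\Pi(b)$ be the result of applying the multiplier $b$ to
\[
\iint\Big(\int u^4dy\Big)\Big(\int u^2dy\Big)dxdt,
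\]
the last two factors having frequencies $\zeta_5,\zeta_6$. Define $\Pi^\gamma_{ij}(b)$ for $i,j\le4$ as before. Then $\iint[\tau_hv][w^2]=\Pi(b)$ with $b\in\cA$, uniformly in $h$. Multiples of $\Sigma\xi$ contribute nothing to these forms.

Let $d\in\R^9$ be the vector of the sums $\xi_i+\xi_j$ with $i$ odd and $j$ even. Set $r_1=(\e L)^3$. Split $b$ into $O(|\log\e|)$ dyadic parts $b_r$, with $|d|\sim r$ for $r>r_1$, and $|d|\lesssim r$ for $r=r_1$. On the support of $b_r$, each odd-even pair $w_i(x,y)\bar w_j(x,y')$ may be projected to $x$-frequencies $O(r)$. By Bernstein's inequality its trace norm is then $\lesssim\e r$ for every $x$.

We claim that for $b'\in\cA$ supported in $\supp b_r$,
\begin{equation}\label{Pi}
|\Pi^\gamma_{ij}(b')|\la B_r:=\begin{cases}\e^3L/r&\text{if }r>r_1,\\ \e^3r^2|I|&\text{if }r=r_1.\end{cases}
\end{equation}
For $r=r_1$, use the trace bound with two pairs in $L^\infty_x$ and one in $L^1_x$. For $r>r_1$, write $b'=r^{-2}|d|^2b''$ with $b''\in\cA$. Modulo $\Sigma\xi$,
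\[
(\xi_1+\xi_2)^2=-(\xi_1+\xi_2)(\xi_3+\xi_4)-(\xi_1+\xi_2)(\xi_5+\xi_6),
\]
and similarly for the other terms of $|d|^2$. Each resulting term has two kernels $Z$ and a third pair of size $\e r$. So (E3) gives \re{Pi}.

Next, for the same $b'$,
\begin{equation}\label{Pibb}
|\Pi(\beta\beta'b')|\la r^2B_r+\e^3rL.
\end{equation}
To see this, differentiate in $t$ the spatial integral in $\Pi^\gamma_{13}(b')$, with $\gamma=1_{(0,\infty)}$, and integrate over $I$. The boundary terms are $\la\e^3r$. The dispersion in $y$ gives $3\Pi(\beta\beta'b')$, as in \re{bb}. For the dispersion in $x$, write $\iota_j\xi_j=\xi_1+d_j$, where $d_j$ is linear in $d$. Then
\[
\sum\xi_j^3=3\xi_1^2\,\Sigma\xi+\sum\iota_jd_j^2(3\xi_1+d_j),
\]
which contributes $\la r^2B_r$ by \re{Pi}. In a nonlinear term, the factor $\cN$ shares its $y$ variable with exactly one other factor. The remaining four factors contain an odd-even pair, which we bound by $\e r$. Then \re{six} gives the bound $\e^3rL$. This proves \re{Pibb}.

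Finally, with $\theta=r^{2/3}$, write
\[
1=\vartheta(\beta/\theta)+(1-\vartheta(\beta/\theta))\vartheta(\beta'/\theta)+\theta^{-2}\beta\beta'g(\beta/\theta)g(\beta'/\theta).
\]
The first two terms give $\theta$ times forms $\Pi^\gamma_{12}$ and $\Pi^\gamma_{14}$. By \re{Pi} and \re{Pibb},
\[
|\Pi(b_r)|\la r^{2/3}B_r+r^{-1/3}\e^3L\lesssim r_1^{-1/3}\e^3L+r_1^{8/3}\e^3|I|.
\]
Summing in $r$ proves \re{foc}, and completes the proof of Proposition \ref{ind}.

\subsection{End of the proof of Proposition \ref{main}}\label{end}
We now know (E1)--(E4) on $[0,T]$ with $L=1$. Hence Lemmas \ref{cons} and \ref{bal} and estimate \re{dual} hold there with $L=1$.

On the support of the symbol of $F_1$ we have $|\Sigma\zeta|\le1/50$, one frequency has size at least $1/2$, and another has size at least $1/5$. These two cannot both form a bad pair with the third, since then $|\Sigma\zeta|\ge1/2$. So $F_1$ is a superposition of terms $P_{1/100}(wG)$, where $G$ is the product of a good pair and $w$ has spectrum in $\{|\zeta|>1/10\}$. Lemma \ref{cons}(a) and \re{dual} give $H_1\la\e^{5/4}$ and $H_1'\la\e^{3/4}$. This proves \re{H} for $N=1$ if $\e_0$ is small.

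Apply Lemma \ref{bal} with $m=\vartheta$, so that $c_2=0$, and integrate \re{law} against $W$. The currents are bounded in $L^\infty_tL^1$, and \re{mass1} follows from \re{J0}. In particular $M_1(t)-M_1(0)\la\e^{6/5}$.

Apply the lemma again with $m=\vartheta\cdot(\xi-\frac12\eta,\frac{\sqrt3}2\eta)$, so that $c_2=1$. We find that
\[
\int e\,\vartheta^2|\hat u|^2d\zeta+\frac\nu2\int(P_\lambda u)^4
\]
varies by $\la\e^{6/5}$ on $[0,T]$. The sharp Gagliardo-Nirenberg inequality \cite{W} reads $\frac12\int f^4\le M_*^{-1}\|f\|_{L^2}^2\int e|\hat f|^2$. So the quantity above is comparable to $\|\nabla P_1u\|_{L^2}^2$ if $\nu=1$ or $M<M_*$. If instead $T\le\e$, the equation, \re{sharp} and the $L^\infty$ bound for pieces show directly that $\|\nabla P_1u\|_{L^2}^2$ varies by $\la\e T+\e^{6/5}$. Since $E_1\sim\|\nabla P_1u\|_{L^2}^2+M_1$, we obtain \re{en1} in all three cases. \qed

\end{document}
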